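\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\la}{\lambda}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\jac}{Jac}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title[Multiplicity one for modular representations]{On multiplicity one for modular representations of $p$-adic orthogonal groups}
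\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Multiplicity one for restrictions and Bessel models of irreducible representations of $p$-adic orthogonal groups is proved in every characteristic $\ell\neq 2,p$, banal or not, unless the Jacquet modules of both representations have a complete cycle of twists of one cuspidal representation among their quotients. In particular, it holds whenever one of the two representations is cuspidal.
\end{abstract}
\maketitle

\section*{Introduction}

In this paper, the multiplicity one theorem of Aizenbud, Gourevitch, Rallis and Schiffmann \cite{AGRS} for $p$-adic orthogonal groups and its version for Bessel models \cite{GGP} are extended to coefficient fields of characteristic $\ell\neq2,p$. Some exception has to be expected, since S\'echerre and Venketasubramanian \cite{SV} found multiplicity two for general linear groups when the residue cardinality is $1$ modulo $\ell$. Modular Gelfand pairs of finite and compact groups are treated by Zhang \cite{Z}. Our result, Theorem \ref{main}, makes no banality assumption. It states that irreducible representations $\pi,\pi'$ can have multiplicity greater than one only if there is a cuspidal representation $\rho$ of a general linear group such that, for \emph{every} integer $i$, there are embeddings $\pi\hookrightarrow\rho\nu^i\rtimes\pi_i$ and $\pi'\hookrightarrow\rho\nu^{i+1/2}\rtimes\pi'_i$, where $\nu=|\det|$.

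The first section fixes the groups and collects the results we quote, notably the stabilization theorem of Dat, Helm, Kurinczuk and Moss \cite{DHKM}. The second section describes the double cosets of a Bessel subgroup. Such double cosets were first studied by Novodvorsky \cite{N}, and our use of a sequence of moments is modeled on Rallis and Schiffmann \cite{RS}. The third section applies the filtration of Bernstein and Zelevinsky \cite{BZ77} to Jacquet modules of Bessel modules. In the fourth section, these two tools are combined with the method of Gelfand and Kazhdan \cite{GK} to treat cuspidal representations, which need be neither supercuspidal nor projective. The main theorem is deduced in the fifth section by removing cuspidal factors, in the manner of Jantzen \cite{J} and M\'inguez \cite{Mi}. The device of replacing a factor by an auxiliary one is taken from \cite{GGP}, M{\oe}glin and Waldspurger \cite{MW} and Chan \cite{C}. The last section gives cases in which the exception cannot occur and an example showing that it cannot be dropped.

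\section{The Groups}

Let $F$ be a finite extension of $\mathbb Q_p$ with uniformizer $\varpi$ and residue cardinality $q$. Let $R$ be an algebraically closed field of characteristic $\ell\neq2,p$, possibly $0$. We fix a square root of $q$ in $R$ and a nontrivial smooth character $\psi:F\to R^\times$. All representations are smooth and have coefficients in $R$. The smooth dual of $B$ is $B^\vee$, and $\ind$ denotes unnormalized compact induction.

A quadratic space $V$ is a finite-dimensional $F$-space with a nondegenerate symmetric bilinear form, and $G(V)$ is its full orthogonal group. The stabilizer $P$ of a totally isotropic subspace $Y$ of dimension $d\geq1$ has Levi factor $M=\GL_d\times G(V_d)$, where $V=Y\oplus V_d\oplus Y^*$. We write $\jac_d$ or $\jac_P$ for the normalized Jacquet functor and $\tau\rtimes\pi$ for normalized induction from $P$. Normalized induction in general linear groups is written $\times$. A representation $B$ of $G(V)$, of any length, is \emph{cuspidal} if $\jac_dB=0$ for all $d\geq1$. With this convention, the group of a hyperbolic plane has no nonzero cuspidal representations.

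We use the general theory of \cite[Chapters I, II]{V} and \cite{D05}, which passes from $\mathrm{SO}(V)$ to $G(V)$ because the index is finite. Thus irreducible representations are admissible and have linearly independent characters. Induction and Jacquet functors are exact, preserve finite length and satisfy the geometric lemma \cite[2.12]{BZ77}.

\subsection{Invariant forms}

\begin{lemma}[``Orbit Lemma'']\label{orbit}
Let a linear algebraic $F$-group act on an $F$-variety, and let $\mathcal G$ and $\Omega$ be their sets of $F$-points. Let $\mathcal F$ be a smooth $\mathcal G$-equivariant sheaf of $R$-spaces on $\Omega$. If the compactly supported sections of $\mathcal F$ carry a nonzero invariant linear form, then some stalk $\mathcal F_\omega$ carries a nonzero linear form fixed by all compact subgroups of the stabilizer of $\omega$.
\end{lemma}

\begin{proof}
Theorems 6.9 and 6.15 of \cite{BZ76}, whose proofs do not depend on the coefficient field, reduce this to a single orbit. There it is Frobenius reciprocity, as modulus characters are trivial on compact subgroups.
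\end{proof}

In applying this, we use that orthogonal groups are generated by reflections and that unipotent groups are unions of compact subgroups. Let $\cH(V)$ be the Hecke algebra of locally constant compactly supported functions on $G(V)$.

\begin{lemma}\label{selfdual}
A skew-symmetric form on $\cH(V)$ which is invariant under left and right translations is zero. Every irreducible representation of $G(V)$ is self-dual.
\end{lemma}

\begin{proof}
We argue as in \cite[Chapter 4]{MVW}. Every element of $G(V)$ is conjugate to its inverse by an element of square $1$, see \cite{W}. Since $\ell\neq2$, the Orbit Lemma shows that conjugation-invariant distributions are fixed by inversion. This is the first assertion. Applied to characters, it gives the second.
\end{proof}

Let $\bar P$ be the stabilizer of $Y^*$, and let $a\in M$ act by $\varpi$ on $Y$ and trivially on $V_d$. Bernstein's stabilization theorem holds over $R$ by \cite[\S4]{DHKM}, see also \cite[\S3]{D09}. We need it in the following form. An invariant pairing $b:B\times B'\to R$ induces an $M$-invariant pairing $b_P:\jac_PB\times\jac_{\bar P}B'\to R$ with
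\begin{equation}\label{stab}
b(a^kx,x')=\delta_P^{1/2}(a^k)\,b_P(a^k\bar x,\bar x')\qquad(x\in B^K,\ x'\in B'^K,\ k\geq k_0).
\end{equation}
Here $K$ is a small open pro-$p$ subgroup with an Iwahori factorization, and $k_0$ depends on $K$ but not on $B$ and $B'$. Moreover, $B^K\to(\jac_PB)^{K\cap M}$ is onto, and the pairing identifies $\jac_{\bar P}(B^\vee)$ with $(\jac_PB)^\vee$.

Let $\cI(V)\subseteq\cH(V)$ be the common annihilator of all cuspidal representations, and put $\cA(V)=\cH(V)/\cI(V)$.

\begin{lemma}\label{asymp}
Let $B$ be a representation of $G(V)$.
\begin{enumerate}
\item[(i)] $B$ is cuspidal if and only if $\cI(V)B=0$. The space $\cA(V)$ is cuspidal for left and for right translations.
\item[(ii)] An invariant skew-symmetric form $b$ on $B$ induces a skew-symmetric form $b_d$ on $\jac_dB$ with
\[
b_d\big((g,h)x,({}^tg^{-1},h)x'\big)=b_d(x,x')\qquad(g\in\GL_d,\ h\in G(V_d)).
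\]
It is preserved by all automorphisms of $B$ preserving $b$. If $b_d=0$ for all $d$, then $B/\rad b$ is cuspidal.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $e_K$ be the idempotent of $K$. By \eqref{stab}, $e_Ka^{k_0}e_K\in\cI(V)$. For $x\in B^K$, the image of $e_Ka^{k_0}x$ in $\jac_PB$ is a nonzero multiple of $a^{k_0}\bar x$. Hence $\cI(V)B=0$ forces $\jac_PB=0$. Duals of cuspidal representations are cuspidal, so $\cI(V)$ is stable under inversion and the second assertion follows.

(ii) Let $w$ exchange dual bases of $Y$ and $Y^*$ and fix $V_d$, and set $b_d(x,x')=b_P(x,wx')$. The invariance properties follow from \eqref{stab}. Since $w^2=1$ and $waw=a^{-1}$, we have $b(a^kx,wx')=-b(a^kx',wx)$. For $K$ normalized by $w$, this yields
\[
b_d(a^k\bar x,\bar x')=-b_d(a^k\bar x',\bar x)=-b_d(\bar x',a^k\bar x)\qquad(x,x'\in B^K,\ k\geq k_0),
\]
so $b_d$ is skew-symmetric. Finally, $B/\rad b$ embeds in $B^\vee$, so $b_P$ embeds $\jac_P(B/\rad b)$ in $(\jac_{\bar P}B)^\vee$.
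\end{proof}

\subsection{Facts about general linear groups}\label{facts}
Let $U$ denote a group of upper unitriangular matrices with its standard generic character $\psi$, and let $\Gamma_d=\ind_U^{\GL_d}\psi$. The letters $\rho,\rho'$ always denote irreducible cuspidal representations of general linear groups. The first three facts below can be found in \cite[Chapter III]{V} and \cite{MS}.
\begin{enumerate}
\item[(F1)] A representation $A$ of the mirabolic group $P_{k+1}=\GL_k\ltimes F^k$ has a functorial filtration with subquotients indexed by $j=0,\dots,k$. The top one, for $j=0$, is $A_{F^k}$. The bottom one is $\cK\otimes A_{U,\psi}$, where $\cK=\ind_U^{P_{k+1}}\psi$. On $\GL_k$, the $j$th subquotient is $E_j\times\Gamma_j$, where $E_j$ is an unramified twist of the derivative $A^{(j+1)}$. Irreducible cuspidal representations of $\GL_{k+1}$ exist and restrict to $\cK$.
\item[(F2)] $\Hom(\Gamma_d,\tau)$ is one-dimensional if $\tau$ is irreducible cuspidal or a product of $d$ characters of $F^\times$.
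\item[(F3)] $\rho\times\rho'$ is reducible if and only if $\rho'\cong\rho\nu^{\pm1}$, and otherwise it is isomorphic to $\rho'\times\rho$. If $\rho\nu\not\cong\rho$, then $\rho$ is supercuspidal. If $\rho\nu^2\not\cong\rho$ and $\rho'=\rho\nu^{\pm1}$, then $\rho\times\rho'$ has two composition factors, with Jacquet modules $\rho\otimes\rho'$ and $\rho'\otimes\rho$.
\item[(F4)] A bilinear form on $\Gamma_d$ invariant under all pairs $(g,{}^tg^{-1})$ is symmetric.
\end{enumerate}
The last fact is proved as in \cite{GK}. Such forms are distributions on $\GL_d$ which are equivariant for ${}^tU\times U$, and exchanging the arguments is transposition. Every double coset which supports such a distribution contains a symmetric matrix, namely the longest permutation matrix of a standard Levi subgroup times a central element of that subgroup. So the Orbit Lemma applies.

\subsection{Frames and multiplicities}
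A \emph{frame} of depth $r\geq0$ in $V$ is a linearly independent sequence $u=(u_0,\dots,u_r)$ with $\ip{u_i}{u_j}=0$ unless $i=j=r$. Its \emph{value} is $c=\ip{u_r}{u_r}$, and it is called \emph{isotropic} if $c=0$ and \emph{anisotropic} otherwise. Two frames are \emph{equivalent} if one arises from the other by adding to each $u_i$ a combination of $u_0,\dots,u_{i-1}$.

Let $H_u\subseteq G(V)$ be the stabilizer of the class of $u$. For $h\in H_u$, let $\la_u(h)$ be the sum over $1\leq i\leq r$ of the coefficients of $u_{i-1}$ in $hu_i$. This defines a homomorphism $\la_u:H_u\to F$. Put $X=\spn(u_0,\dots,u_{r-1})$, and let $G_u$ be the stabilizer of $u_r$ in $G(X^\perp/X)$. The natural surjection $\pr_u:H_u\to G_u$ has a unipotent kernel $N_u$. Let $W_u$ be the quotient of $\spn(u)^\perp$ by its radical. All these objects depend only on the class of $u$.

If we identify $W_u$ with a complement $W$ of that radical, then $G(W)$ becomes a subgroup of $H_u$ fixing all $u_i$. We have $G_u=G(W)$ for anisotropic $u$ and $G_u=W\rtimes G(W)$ for isotropic $u$. We also allow the \emph{empty frame}, for which $H_u=G_u=G(V)$, $N_u=1$ and $\la_u=0$.

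We identify the Lie algebra of $G(V)$ with $\Lambda^2V$ by $(x\wedge y)v=\ip yvx-\ip xvy$. Then the Lie algebra of $N_u$ is spanned by the elements
\begin{equation}\label{lie}
u_i\wedge v\quad(i<r,\ v\perp u_0,\dots,u_i),\qquad\text{and}\qquad d\la_u(u_i\wedge v)=\ip{u_{i+1}}v.
\end{equation}

For a representation $B$ of $G(V)$, let $J_uB$ be the largest quotient on which $N_u$ acts by $\psi\circ\la_u$. It is a representation of $G_u$, where $\pr_u(h)$ acts as $\psi(-\la_u(h))h$. If $u$ is anisotropic, $W\cong W_u$, and $\pi,\pi'$ are representations of finite length of $G(V)$ and $G(W)$, we call $\pi,\pi'$ (in either order) a \emph{Bessel pair} and set
\[
m(\pi,\pi')=m(\pi',\pi)=\dim\Hom_{G(W)}(J_u\pi\otimes\pi',R).
\]
By Witt's theorem, this does not depend on $u$. Two spaces carry Bessel pairs exactly when they differ by a line in the Witt group, so hyperbolic planes may be added to or removed from either of them. For irreducible $\pi'$, Lemma \ref{selfdual} shows that $m(\pi,\pi')$ is the usual Bessel multiplicity. In depth $0$, it is $\dim\Hom_{G(W)}(\pi,\pi')$.

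\section{Relative Position of Two Frames}

By an involution we mean an isometry of square $1$.

\begin{lemma}\label{extend}
An involution of an arbitrary subspace of a quadratic space extends to an involution of the whole space.
\end{lemma}

\begin{proof}
Its eigenspaces $E^+$ and $E^-$ are orthogonal and meet in $0$. Choose vectors dual to a basis of $\rad E^+$ and orthogonal both to $E^-$ and to a complement of $\rad E^+$ in $E^+$. Together with $E^+$, they span a nondegenerate subspace orthogonal to $E^-$. Take $1$ on this subspace and $-1$ on its orthogonal complement.
\end{proof}

\begin{lemma}\label{position}
Let $u,u'$ be anisotropic frames in $V$ of the same depth $r$ and the same value $c$, and put $\la=\la_u+\la_{u'}$ on $H_u\cap H_{u'}$. After replacing $u,u'$ by equivalent frames, one of the following holds.
\begin{enumerate}
\item[(a)] $\la$ does not vanish on $N_u\cap N_{u'}$.
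\item[(b)] There is a totally isotropic subspace $Y\neq0$ of $W_u$ such that every element of the unipotent radical of its stabilizer is $\pr_u(s)$ for some $s\in H_u\cap N_{u'}$ with $\la(s)=0$.
\item[(c)] There are an involution $\theta\in G(V)$ with $\theta u=u'$ and a possibly empty frame $y$ in $W_u$ with the following two properties.
\begin{enumerate}
\item[(c1)] Every $n\in N_y$ is $\pr_u(s)$ for some $s\in H_u\cap N_{u'}$ with $\la(s)=\la_y(n)$.
\item[(c2)] There is a subgroup $S\subseteq G(V)$, generated by compact subgroups, which fixes all $u_i$ and commutes with $\theta$, such that $\pr_u(S)$ fixes all $y_j$ and $\pr_y\pr_u(S)=G_y$.
\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $r$ and assume that (a) fails. Then $d\la_u$ and $-d\la_{u'}$ extend from the Lie algebras of $N_u$ and $N_{u'}$ to a common linear form $x\wedge v\mapsto\ip{\xi x}v$, where $\xi$ is a skew-adjoint operator. By \eqref{lie}, $\xi u_i\equiv u_{i+1}$ modulo $u_0,\dots,u_i$ for $i<r$, and similarly for $-\xi$ and $u'$. Passing to equivalent frames, we get $u_i=\xi^iu_0$ and $u'_i=(-\xi)^iu'_0$. Therefore
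\begin{equation}\label{hankel}
\ip{u_i}{u'_j}=\mu_{i+j},\qquad\text{where }\mu_k=\ip{u_0}{(-\xi)^ku'_0}.
\end{equation}

Suppose first that $\mu_k\neq0$ for some $k<r$, and take $k$ minimal. By \eqref{hankel}, the vectors $u_0,\dots,u_k,u'_0,\dots,u'_k$ are a basis of a nondegenerate subspace $E$, and exchanging each $u_i$ with $u'_i$ is an involution of $E$. For $j>k$, the vector $u_j$ lies in $\spn(u_0,\dots,u_k)\oplus E^\perp$. We may thus replace it by its component in $E^\perp$, and likewise for $u'_j$. These components form two frames of depth $r-k-1$ in $E^\perp$. The inclusion $G(E^\perp)\subseteq G(V)$ respects the groups $H$ and $N$ and the maps $\pr$ and $\la$. So the assertion follows by induction, an involution of $E^\perp$ being extended by the above involution of $E$.

From now on, let $\mu_0=\dots=\mu_{r-1}=0$. Let $t$ be the least integer with $0\leq t<r$ and $\mu_{r+t}\neq0$, and put $t=r$ if there is none. Then $u'_0,\dots,u'_t$ are orthogonal to $X$, and $u'_0,\dots,u'_{t-1}$ are orthogonal to $u_r$ as well. For $j\leq t$, let $y_j\in W_u$ be the class of $u'_j-c^{-1}\mu_{r+j}u_r$. We have $\ip{y_i}{y_j}=0$ unless $i=j=t$, and
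\begin{equation}\label{value}
\ip{y_t}{y_t}=\ip{u'_t}{u'_t}-c^{-1}\mu_{r+t}^2.
\end{equation}
Let $i<t$, let $\bar v\in W_u$ be orthogonal to $y_0,\dots,y_i$, and let $v\in\spn(u)^\perp$ lift it. Then $v\perp u'_0,\dots,u'_i$, so $s=\exp(u'_i\wedge v)$ lies in $N_{u'}$. It fixes all $u_j$, and \eqref{lie} gives
\begin{equation}\label{elements}
\pr_u(s)=\exp(y_i\wedge\bar v),\qquad\la(s)=\ip{y_{i+1}}{\bar v}.
\end{equation}

\emph{Case 1: $y_0=0$.} Then $u'_0=Q(\xi)u_0$ for a polynomial $Q$ of some degree $j\leq r$. Both sequences $\ip{u_0}{\xi^ku_0}$ and $\ip{u'_0}{\xi^ku'_0}$ have their first nonzero term at $k=2r$. On the other hand, the relation makes the second one nonzero at $k=2r-2j$. So $j=0$, and comparing values gives $u'_i=\epsilon(-1)^iu_i$ with $\epsilon=\pm1$. Let $W$ be a complement of $X$ in $\spn(u)^\perp$. Lemma \ref{extend}, applied in $W^\perp$, provides an involution $\theta$ with $\theta u=u'$ which is trivial on $W$. Then (c) holds with the empty frame and $S=G(W)$.

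\emph{Case 2: $y_0\neq0$ and $y_0,\dots,y_t$ are dependent.} Take $j$ minimal such that $y_j$ lies in $Y=\spn(y_0,\dots,y_{j-1})$. This space is nonzero and totally isotropic. The unipotent radical of its stabilizer is generated by the elements $\exp(y_i\wedge\bar v)$ with $i<j$ and $\bar v\perp Y$. For these, $\la(s)=0$ in \eqref{elements}, so (b) holds.

\emph{Case 3: $y=(y_0,\dots,y_t)$ is independent.} Then $y$ is a frame, and (c1) follows from \eqref{lie} and \eqref{elements}. The $2r+2$ vectors $u_i,u'_j$ are independent. Indeed, pairing a linear relation with $X$ and using \eqref{hankel} eliminates the $u'_j$ with $j>t$, and projecting to $W_u$ eliminates the other $u'_j$. By \eqref{hankel}, exchanging $u$ and $u'$ is therefore an involution of their span.

A vector of $\spn(y)^\perp\subseteq W_u$ has a lift orthogonal to $u$ and to $u'_0,\dots,u'_t$. By \eqref{hankel}, adding a vector of $X$ makes this lift orthogonal to $u'_{t+1},\dots,u'_r$ too. So a complement of the radical of $\spn(y)^\perp$ lifts to a nondegenerate subspace $Z\subseteq V$ orthogonal to $u$ and $u'$. By Lemma \ref{extend}, the exchange extends to an involution $\theta$ of $Z^\perp$.

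If $y$ is anisotropic, we let $\theta$ be trivial on $Z$ and take $S=G(Z)$. If $y$ is isotropic, then \eqref{value} forces $t=r$ and $\mu_{2r}=\epsilon c$ with $\epsilon=\pm1$. The vector $z=u'_r-\epsilon u_r$ lifts $y_r$, is orthogonal to $u$ and $u'$, and satisfies $\theta z=-\epsilon z$. We let $\theta$ act by $-\epsilon$ on $Z$, and let $S$ be generated by $G(Z)$ and the elements $\exp(z\wedge v)$ with $v\in Z$. In both cases (c2) holds.
\end{proof}

\section{Jacquet Modules of Bessel Modules}

Let $u$ be an anisotropic frame of depth $r$ in $V$, and let $W$ be a complement of $X$ in $\spn(u)^\perp$. Let $Y\subseteq W$ be totally isotropic with basis $y_1,\dots,y_d$. Then
\[
u^+=(u_0,\dots,u_{r-1},y_1,\dots,y_d,u_r)
\]
is a frame of depth $k=r+d$ with $W_{u^+}=W_d$.

\begin{lemma}\label{filtration}
Let $B$ be a representation of $G(V)$.
\begin{enumerate}
\item[(i)] If $r=0$, then $\jac_d(B|_{G(W)})$ has a filtration with bottom term $\Gamma_d\otimes J_{u^+}B$ and top term $\nu^{1/2}\jac_dB$. The other terms have the form $E_j\times\Gamma_j$ with $0<j<d$, where $E_j$ is, on $\GL_{d-j}$, a quotient of an unramified twist of $\jac_{d-j}B$.
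\item[(ii)] If $B$ is cuspidal and $r$ is arbitrary, then $\jac_d(J_uB)\cong\Gamma_d\otimes J_{u^+}B$, functorially in $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $Z=X\oplus Y$. Let $N_Z$ be the unipotent radical of the stabilizer of $Z$ in $G(V)$, and let $N^0\subseteq N_Z$ have Lie algebra $Z\wedge(Z\oplus W_d)$. The action on $Z\oplus Fu_r$ identifies $\GL(Z)\ltimes N_Z/N^0$ with $P_{k+1}$. So $A=B_{N^0}$ is a representation of $P_{k+1}\times G(W_d)$, and $A_{U,\psi}=J_{u^+}B$. For $j<k$, the unipotent radical attached to the first $k-j$ vectors of $u^+$ acts trivially on $A^{(j+1)}$. Hence this derivative is a quotient of a twist of $\jac_{k-j}B$.

For $r=0$, $A$ is the unnormalized Jacquet module of $B|_{G(W)}$. The modulus characters of the stabilizers of $Y$ in $G(V)$ and $G(W)$ have ratio $\nu$, so (i) follows from (F1).

If $B$ is cuspidal, (F1) gives $A=\cK\otimes J_{u^+}B$. Up to a twist, $\jac_d(J_uB)$ is the space of twisted coinvariants of $A$ under the image $N'$ of $N_u$ in $P_{k+1}$. Since twisting does not change $\Gamma_d$, it remains to see that $\cK_{N',\psi}\cong\Gamma_d$. Realize $\cK$ on an irreducible cuspidal representation of $\GL(Z\oplus Fu_r)$, and now order the basis as $u_0,\dots,u_r,y_1,\dots,y_d$. Then $N'$ is the unipotent radical of type $(1^r,d+1)$ with its standard character. Apply (F1) to the other mirabolic group, the stabilizer of the first basis vector. It shows that the coinvariants are compactly induced from $(U,\psi)$ to the stabilizer of $u_r$ in $\GL_{d+1}$. On $\GL(Y)$, this is $\Gamma_d$.
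\end{proof}

\section{Cuspidal Representations}

We apply $J_u$ to $\cA(V)$ and $\cH(V)$ with respect to right translations. Together with left translations, this gives representations of $G(V)\times G_u$.

\begin{theorem}\label{skew}
For every quadratic space $V$ and every frame $u$ in $V$, a $G(V)\times G_u$-invariant skew-symmetric form $b$ on $J_u\cA(V)$ is zero.
\end{theorem}

\begin{proof}
The empty frame is covered by Lemma \ref{selfdual}. For the other frames, we use induction on the dimension of $W=W_u$, for all $V$ simultaneously. Put $B=J_u\cA(V)$.

\emph{Isotropic frames.} Here $G_u=W\rtimes G(W)$. By Fourier transform on the vector group $W$, the space $B$ consists of the compactly supported sections of a sheaf on $W$. Its stalk $B_\zeta$ is the space of coinvariants for $v\mapsto\psi(\ip v\zeta)$. The stalk $B_0$ is a quotient of the Jacquet module of $\cA(V)$ attached to $\spn(u)$, so it is zero. For $\zeta\neq0$, the sequence $\tilde u=(u_0,\dots,u_r,\zeta)$ is a frame with $\dim W_{\tilde u}<\dim W$. The stabilizer of $\zeta$ in $G(W)$ is $G_{\tilde u}$, and $B_\zeta=J_{\tilde u}\cA(V)$.

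Let $\iota=-1\in G(W)$ and $b'(x,x')=b(x,\iota x')$. This form is skew-symmetric and invariant under $G(V)\times G(W)$, and $b'(vx,x')=b'(x,vx')$ for $v\in W$. It is thus a linear form on the sections of the sheaf with stalks $B_\zeta\otimes B_\zeta$. Let $\ZZ/2$ act on this sheaf by minus the exchange of factors. By the Orbit Lemma and induction, $b'=0$.

\emph{Anisotropic frames.} We first show that $B/\rad b$ is cuspidal for $G(W)$. By Lemmas \ref{asymp} and \ref{filtration}(ii), $b$ induces skew-symmetric forms $b_d$ on $\Gamma_d\otimes J_{u^+}\cA(V)$. By (F4), the expression $b_d(\gamma\otimes x,\gamma'\otimes x')$ is symmetric in $\gamma,\gamma'$. Hence it is skew-symmetric in $x,x'$. For fixed $\gamma,\gamma'$, it is invariant under $G(V)\times G(W_d)$, so it vanishes by induction. Lemma \ref{asymp}(ii) now proves the claim.

Next, for $f\in\cH(V)$, $g\in G(V)$ and $h\in G(W)$, put
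\[
\Phi_f(g)(h)=\int_{N_u}f(gh^{-1}n)\,\psi(-\la_u(n))\,dn.
\]
This identifies $J_u\cH(V)$ with $\ind_{H_u}^{G(V)}\cH(W)$. Here $s\in H_u$ acts on $\cH(W)$ as $\psi(-\la_u(s))$ times right translation by $\pr_u(s)$, and the commuting action of $G(W)$ is by left translations on $\cH(W)$. By the claim, the pullback of $b$ descends to $\ind_{H_u}^{G(V)}\cA(W)$.

Let $\Omega=G(V)/H_u$ be the set of classes of frames with the same depth and value as $u$. We have turned $b$ into a linear form on the sections of a sheaf on $\Omega\times\Omega$ with stalks $\cA(W)\otimes\cA(W)$. It is invariant under $G(V)\times G(W)\times\ZZ/2$, where $\ZZ/2$ again acts by minus the exchange. Suppose $b\neq0$. The Orbit Lemma yields a point, which we may take to be $(u,u')$ with $u'=gu$, and a nonzero left-invariant bilinear form $\phi$ on $\cA(W)$ with
\begin{equation}\label{stalk}
\phi\big(\pr_u(s)x,\ \pr_u(g^{-1}sg)x'\big)=\psi\big(\la_u(s)+\la_{u'}(s)\big)\,\phi(x,x')
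\end{equation}
whenever $s$ lies in a compact subgroup of $H_u\cap H_{u'}$. We now apply Lemma \ref{position}.

In case (a), the algebraic homomorphism $\la_u+\la_{u'}$ maps $N_u\cap N_{u'}$ onto $F$, so $\phi=0$. In case (b), $\phi$ factors in its first argument through a Jacquet module of $\cA(W)$, so again $\phi=0$.

In case (c), take $g=\theta$. The product of $\theta$ with the generator of $\ZZ/2$ has order two and fixes the point. It acts on the stalk by $x\otimes x'\mapsto-x'\otimes x$, so $\phi$ is skew-symmetric. By (c1) and \eqref{stalk}, $\phi$ factors through $J_y\cA(W)$ in the first argument, hence in both. By (c2), it is invariant under $G_y$. Either $y$ is empty or $\dim W_y<\dim W$, so $\phi=0$ by Lemma \ref{selfdual} or by induction. Each case is thus contradictory.
\end{proof}

\begin{corollary}\label{cusp}
Let $\pi,\pi'$ be a Bessel pair of irreducible representations. If the representation $\pi$ of the larger group is cuspidal, then $m(\pi,\pi')\leq1$.
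\end{corollary}

\begin{proof}
By Lemma \ref{selfdual}, each of $\pi,\pi'$ carries a nondegenerate invariant form, which is symmetric or skew-symmetric by Schur's lemma. Suppose that $\phi_1,\phi_2:J_u\pi\to\pi'$ are independent, and put $\beta(x,x')=(\phi_1x,\phi_2x')_{\pi'}$. The action map gives a surjection $J_u\cA(V)\to\pi\otimes J_u\pi$. By Theorem \ref{skew}, the form $(\,,)_\pi\otimes\beta$ is symmetric, so $\beta$ is symmetric or skew-symmetric. But $(\phi_1,\phi_2)$ maps onto $\pi'\oplus\pi'$. We can therefore choose $x,x'$ with $\phi_2x=0$ and $\beta(x,x')\neq0$. Then $\beta(x',x)=0$, a contradiction.
\end{proof}

\section{Removing Cuspidal Factors}

For a representation $\pi$ of $G(V)$ of finite length, define the finite set
\[
L(\pi)=\{\rho\mid\rho\text{ irreducible cuspidal on some }\GL_d,\ \Hom_{\GL_d}(\jac_d\pi,\rho)\neq0\}
\]
of isomorphism classes. Let $\pi$ be irreducible. Then $\rho\in L(\pi)$ if and only if $\pi$ embeds in $\rho\rtimes\pi_1$ for an irreducible $\pi_1$. By Lemma \ref{selfdual}, $\pi$ is then also a quotient of $\rho^\vee\rtimes\pi_1$. The set $L(\pi)$ is empty exactly when $\pi$ is cuspidal. Since properly induced representations have no cuspidal quotients, the geometric lemma gives
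\begin{equation}\label{letters}
L(\rho\rtimes\pi)\subseteq L(\pi)\cup\{\rho,\rho^\vee\}
\end{equation}
for every $\pi$ of finite length.

Consider the composition factors of the Jacquet modules of $\pi$ for all Levi subgroups $\GL_1^k\times G(V_k)$. A character $\chi$ of $F^\times$ is \emph{foreign} to $\pi$ if no $\GL_1$-component of such a factor is an unramified twist of $\chi^{\pm1}$. A sequence $\chi_1,\chi_2,\dots$ is foreign to $\pi$ if every term is, and if $\chi_i\chi_j^{\pm1}$ is ramified for $i\neq j$. The units of $F$ have infinitely many characters of $p$-power order, so there are arbitrarily long sequences foreign to any finite set of representations. By the geometric lemma, each term of such a sequence is also foreign to the representations induced from $\pi$ and other terms.

\begin{lemma}\label{corankone}
Let $\pi,\pi'$ be a Bessel pair on $V,W$ with $\dim V=\dim W+2d+1$.
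\begin{enumerate}
\item[(i)] If $d=0$ and $\chi$ is foreign to $\pi$, then $m(\pi,\chi\rtimes\pi')=m(\pi,\pi')$.
\item[(ii)] If $\tau=\chi_1\times\dots\times\chi_d$ with all $\chi_i$ foreign to $\pi$, then $m(\pi,\tau\rtimes\pi')=m(\pi,\pi')$.
\item[(iii)] If $\rho$ is a representation of $\GL_d$ with $\rho\nu^{-1/2}\notin L(\pi)$, then $m(\pi,\rho^\vee\rtimes\pi')\leq m(\pi,\pi')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The sum of $W$ and a hyperbolic plane contains $V$ as a hyperplane. Its isotropic lines outside $V$ form one open $G(V)$-orbit with stabilizer $G(W)$. Those inside $V$, if any, form one closed orbit. So we have an exact sequence
\[
0\to\ind_{G(W)}^{G(V)}\pi'\to(\chi\rtimes\pi')|_{G(V)}\to Q\to0,
\]
where $Q$ is zero or $\chi\nu^{1/2}\rtimes(\pi'|_{G(V_1)})$. In the latter case,
\[
\Ext^i(Q,\pi^\vee)\cong\Ext^i(\pi,Q^\vee)\cong\Ext^i\big(\jac_1\pi,\ \chi^{-1}\nu^{-1/2}\otimes(\pi'|_{G(V_1)})^\vee\big).
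\]
These groups vanish, because the central $\GL_1$ has no character in common on the two arguments. Frobenius reciprocity for the first term of the sequence gives (i).

(ii) We have $m(\pi,\tau\rtimes\pi')=\dim\Hom(A,\tau^\vee\otimes\pi'^\vee)$, where $A$ is the Jacquet module of the restriction of $\pi$ described in Lemma \ref{filtration}(i). By (F2), the corresponding space for the bottom term of $A$ has dimension $m(\pi,\pi')$. Let $Q$ be another term. By the geometric lemma, its Jacquet module for the diagonal torus of $\GL_d$ has a finite filtration. On each subquotient, some factor $\GL_1$ acts by an unramified twist of a component occurring for $\pi$, hence by none of the $\chi_j^{-1}$. So $\Ext^i(Q,\tau^\vee\otimes\pi'^\vee)=0$ for all $i$, which gives (ii).

(iii) Now we consider $\Hom(A,\rho\otimes\pi'^\vee)$. The top term has no nonzero map to $\rho\otimes\pi'^\vee$ by hypothesis, and the intermediate terms have none because they are properly induced. So restriction to the bottom term is injective, and (F2) applies.
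\end{proof}

We next remove the conditions on the dimensions, so that either representation may be the larger one.

\begin{lemma}\label{remove}
Let $\pi,\pi'$ be any Bessel pair.
\begin{enumerate}
\item[(i)] If $\chi$ is foreign to $\pi$ and $\pi'$, then $m(\chi\rtimes\pi,\pi')=m(\pi,\pi')$.
\item[(ii)] If $\rho\nu^{-1/2}\notin L(\pi')$, then $m(\rho^\vee\rtimes\pi,\pi')\leq m(\pi,\pi')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau,\tau'$ be possibly empty products formed from disjoint parts of a sequence foreign to $\pi$ and $\pi'$. Suppose that the spaces carrying $\tau\rtimes\pi$ and $\tau'\rtimes\pi'$ differ in dimension by one. Then
\begin{equation}\label{stable}
m(\tau\rtimes\pi,\tau'\rtimes\pi')=m(\pi,\pi').
\end{equation}
Indeed, if the product on the larger space is not empty, we remove its first character by Lemma \ref{corankone}(i) and use induction. If it is empty, we apply Lemma \ref{corankone}(ii).

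(i) Choose $\tau,\tau'$ as above for the pair $\chi\rtimes\pi,\pi'$. By \eqref{stable}, both sides equal $m(\tau\times\chi\rtimes\pi,\tau'\rtimes\pi')$.

(ii) Choose $\tau,\tau'$ from a sequence foreign to $\pi$, $\pi'$ and $\rho^\vee\rtimes\pi$, such that the space of $\tau'\rtimes\pi'$ has dimension one more than that of $\tau\times\rho^\vee\rtimes\pi$. By (F3), $\tau\times\rho^\vee\cong\rho^\vee\times\tau$. By \eqref{letters}, $\rho\nu^{-1/2}\notin L(\tau'\rtimes\pi')$. So (i) and Lemma \ref{corankone}(iii) give
\[
m(\rho^\vee\rtimes\pi,\pi')=m\big(\rho^\vee\rtimes(\tau\rtimes\pi),\tau'\rtimes\pi'\big)\leq m(\tau\rtimes\pi,\tau'\rtimes\pi')=m(\pi,\pi').\qedhere
\]
\end{proof}

For $\ell>0$, the set $\rho\nu^\ZZ$ is finite, and we call it the \emph{cycle} of $\rho$. There is no extreme exponent on a cycle at which to apply Lemma \ref{remove}(ii). However, one gap suffices, because removing a factor as often as possible creates the next gap.

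\begin{theorem}\label{main}
Let $\ell\neq2,p$, and let $\pi,\pi'$ be a Bessel pair of irreducible representations. Then $m(\pi,\pi')\leq1$, unless there is an irreducible cuspidal representation $\rho$ of some $\GL_d(F)$ with
\begin{equation}\label{cycle}
\rho\nu^\ZZ\subseteq L(\pi)\qquad\text{and}\qquad\rho\nu^{1/2+\ZZ}\subseteq L(\pi').
\end{equation}
\end{theorem}

\begin{proof}
Assume that no such $\rho$ exists, a condition which is symmetric in $\pi$ and $\pi'$. We use induction on the sum of the dimensions of the two spaces. If $L(\pi)$ and $L(\pi')$ are both empty, Corollary \ref{cusp} applies.

Otherwise, the inclusions $\nu^{-1/2}L(\pi)\subseteq L(\pi')$ and $\nu^{-1/2}L(\pi')\subseteq L(\pi)$ cannot both hold. As the sets are finite, they would be equalities and give \eqref{cycle}. By symmetry, we may assume that there is $\rho\in L(\pi)$ with $\rho\nu^{-1/2}\notin L(\pi')$. Choose an irreducible $\pi_1$ with $\pi\hookrightarrow\rho\rtimes\pi_1$. Since $\pi$ is a quotient of $\rho^\vee\rtimes\pi_1$, Lemma \ref{remove}(ii) gives $m(\pi,\pi')\leq m(\pi_1,\pi')$. If $\rho'\in L(\pi_1)$ lies outside $\rho\nu^\ZZ$, then by (F3)
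\[
\pi\hookrightarrow\rho\times\rho'\rtimes\pi_2\cong\rho'\times\rho\rtimes\pi_2
\]
for some $\pi_2$, so $\rho'\in L(\pi)$.

Repeating this with the same $\rho$ as long as possible, we reach an irreducible representation $\pi_0$ of a smaller group with
\[
m(\pi,\pi')\leq m(\pi_0,\pi'),\qquad\rho\notin L(\pi_0),\qquad L(\pi_0)\subseteq L(\pi)\cup\rho\nu^\ZZ.
\]
A set $\rho'\nu^\ZZ$ contained in $L(\pi_0)$ is different from $\rho\nu^\ZZ$, hence contained in $L(\pi)$. So the pair $\pi_0,\pi'$ satisfies our assumption again, and $m(\pi_0,\pi')\leq1$ by induction.
\end{proof}

For $\ell=0$, the sets $\rho\nu^\ZZ$ are infinite and \eqref{cycle} is impossible. In that case we recover the orthogonal case of \cite{AGRS} and \cite[\S15]{GGP}, neither of which has been used.

\section{Discussion of Complete Cycles}

Condition \eqref{cycle} concerns only the cuspidal quotients of Jacquet modules for maximal parabolic subgroups. It places no restriction on the rest of the supercuspidal support, and it can be excluded by looking at one representation alone.

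\begin{corollary}
Let $\ell\neq2,p$, and let $\pi$ be irreducible. In each of the following cases, $m(\pi,\pi')\leq1$ for every irreducible $\pi'$ forming a Bessel pair with $\pi$, whether on a larger or on a smaller space.
\begin{enumerate}
\item[(i)] $\pi$ is cuspidal.
\item[(ii)] $\pi$ is a character and $q\neq1$ in $R$.
\item[(iii)] $\pi=\rho_1\times\dots\times\rho_k\rtimes\sigma$ with $\sigma$ cuspidal and $\rho_i\nu^2\not\cong\rho_i$ for all $i$. If $q^2\neq1$ in $R$, this includes all irreducible principal series.
\end{enumerate}
\end{corollary}

\begin{proof}
In (i), $L(\pi)$ is empty. In (ii), it consists of at most one character of $F^\times$, and $\nu\neq1$. In (iii), irreducibility allows us to permute the $\rho_i$ by (F3) and to dualize the last one by Lemma \ref{selfdual}. Suppose that $\alpha\nu^\ZZ\subseteq L(\pi)$. By \eqref{letters}, this cycle consists of some of the $\rho_i$ and $\rho_i^\vee$, so it has at least three elements. Choose $\beta\in\{\alpha\nu,\alpha\nu^{-1}\}$ different from $\alpha^\vee$. Then $\alpha$ and $\beta$ belong to different indices, so $\pi\cong\alpha\times\beta\rtimes\pi_2$ for some $\pi_2$. This is reducible by (F3), a contradiction.
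\end{proof}

A complete cycle also needs room in the group. This requires an argument, since $\rho$ and $\rho^\vee$ may both come from a single cuspidal factor.

\begin{lemma}\label{room}
Let $\pi$ be an irreducible representation of $G(V)$, and let $\rho\nu^\ZZ\subseteq L(\pi)$ be a cycle of $o$ representations of $\GL_d$. Unless $o=2$ and $\rho^\vee\cong\rho\nu$, the Witt index of $V$ is at least $od$.
\end{lemma}

\begin{proof}
This is clear for $o=1$, so by (F3) we may assume that the cycle is supercuspidal. Embed $\pi$ in $\rho_1\times\dots\times\rho_k\rtimes\sigma$ with $\sigma$ cuspidal. By the geometric lemma, the supercuspidal general linear components of a composition factor of any Jacquet module of $\pi$ are, up to duality, $\rho_i$ with distinct indices. It therefore suffices to show the following: if $\alpha\not\cong\alpha^\vee$ both lie in the cycle, then $\rho_i\in\{\alpha,\alpha^\vee\}$ for at least two indices $i$.

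Suppose that there is only one such index. By hypothesis $o\geq3$, so we can choose $\beta\in\{\alpha\nu,\alpha\nu^{-1}\}$ different from $\alpha^\vee$. Write $\pi\hookrightarrow\alpha\rtimes\pi_1$ with $\pi_1$ irreducible. As $\pi$ is a quotient of $\alpha^\vee\rtimes\pi_1$, \eqref{letters} gives $\beta\in L(\pi_1)$. So $\pi\hookrightarrow\alpha\times\beta\rtimes\pi_2$ with $\pi_2$ irreducible. Since $\alpha\otimes\beta\otimes\pi_2$ occurs in a Jacquet module of $\pi$, neither $\alpha$ nor $\alpha^\vee$ occurs in $\jac_d\pi_2$.

Now $\pi$ is a subquotient of $\tau\rtimes\pi_2$ for a composition factor $\tau$ of $\alpha\times\beta$. By (F3) and the geometric lemma, the supercuspidal components which $\tau$ contributes to $\jac_d(\tau\rtimes\pi_2)$ are either $\alpha,\beta^\vee$ or $\beta,\alpha^\vee$. So one of $\alpha,\alpha^\vee$ is missing from $L(\pi)$, a contradiction.
\end{proof}

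\begin{corollary}
Let $n$ be the Witt index of the larger space. If $q^j\neq1$ in $R$ for $1\leq j\leq n$, in particular if $\ell$ is banal for its group, then \eqref{cycle} does not occur.
\end{corollary}

\begin{proof}
Assume \eqref{cycle}, with $o$ and $d$ as above. Central characters give $q^{od}=1$, so $od>n$. By Lemma \ref{room} for $\pi$, we have $o=2$ and $\rho^\vee\cong\rho\nu$. Then $\rho\nu^{1/2}$ is self-dual, and Lemma \ref{room} for $\pi'$ gives a contradiction.
\end{proof}

We end by showing that multiplicity one does fail for some pairs satisfying \eqref{cycle}.

\begin{example}\label{two}
Let $W\subset V$ have codimension one, and let $\rho$ be a representation of $\GL_d$ with $\rho\nu\cong\rho\not\cong\rho^\vee$. Let $\phi_0:\pi_0\to\pi'_0$ be a nonzero $G(W_d)$-map between irreducible representations of $G(V_d)$ and $G(W_d)$, with $\pi'_0$ cuspidal. Suppose that
\[
\pi=\rho\rtimes\pi_0\qquad\text{and}\qquad\pi'=\rho\nu^{1/2}\rtimes\pi'_0
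\]
are irreducible. We claim that $m(\pi,\pi')\geq2$.

Restricting functions to $G(W)$ and applying $\phi_0$ gives a nonzero map $\phi_1:\pi\to\pi'$. By self-duality, we also have $\pi\cong\rho^\vee\rtimes\pi_0$ and $\pi'\cong\rho^\vee\nu^{1/2}\rtimes\pi'_0$. These realizations give a second nonzero map $\phi_2$. Let $N_W\subsetneq N_V$ be the two unipotent radicals, and let $\mathrm{ev}$ be evaluation at $1$ in the second realization of $\pi'$. Then $\mathrm{ev}\circ\phi_2$ is $N_V$-invariant.

In the first realization, only the closed and the big cell contribute to $\jac_d\pi'$. As $\rho\not\cong\rho^\vee$, the map $\mathrm{ev}$ is nonzero on the contribution of the big cell. For $f\in\pi$ supported on the big cell, $\mathrm{ev}(\phi_1f)$ is therefore $\int_{N_W}\phi_0f(wn)\,dn$, up to an isomorphism. This is not $N_V$-invariant, so $\phi_1$ and $\phi_2$ are independent.

The assumptions hold, for instance, if $q=1$ in $R$, $W$ is a hyperbolic plane, $\pi_0$ and $\pi'_0$ are trivial, and $\rho$ is a character with ramified square.
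\end{example}

\begin{remark}
The cycle in Example \ref{two} has length one, as do all cycles when $q=1$ in $R$. We do not claim that \eqref{cycle} always forces a higher multiplicity, and we do not know whether longer cycles alone can cause one. The assumption $\ell\neq2$ is needed for our arguments with skew-symmetric forms.
\end{remark}

\end{document}
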